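\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sV}{\mathscr V}
\newcommand{\sL}{\mathscr L}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\sq}{\sqrt{-1}}
\newcommand{\Ex}{\mathrm{Ex}}
\newcommand{\Bad}{\mathrm{Bad}}
\newcommand{\mero}{\dashrightarrow}
\DeclareMathOperator{\supp}{supp}

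\begin{document}
\title{RC-positivity and compact singularities of meromorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a compact set with connected complement in a Stein manifold $\Omega$ of dimension $N\geq2$. We prove that every meromorphic map from $\Omega\setminus K$ to a compact complex $N$-fold $X$ extends to the complement of a finite set. This was conjectured by Ivashkovich and Shiffman, who proved it for $N=3$. The map extends to all of $\Omega$ unless $K_X^{-1}$ is RC-positive and $X$ carries a pseudo-effective flat line bundle which is not unitary flat.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By Hartogs' theorem, holomorphic functions of several variables have no compact singularities. Maps into compact complex manifolds can have them, as the projection of $\C^N\setminus\{0\}$ onto a Hopf manifold shows. Ivashkovich and Shiffman \cite{IS00} predicted that, in equal dimensions, nothing worse can happen.

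\begin{conjecture}\label{conj}
Let $\Omega$ be a connected Stein manifold and $X$ a compact complex manifold, both of dimension $N\geq2$. Let $K\subset\Omega$ be compact, with $\Omega\setminus K$ connected. Then every meromorphic map $f:\Omega\setminus K\mero X$ extends meromorphically to the complement of a finite set. If this set is minimal, then $f$ sends a small sphere around each of its points to a cycle which is not homologous to zero.
\end{conjecture}

\noindent When $X$ is K\"ahler, $f$ extends to all of $\Omega$ by a theorem of Ivashkovich \cite{Iv92}, which followed work of Griffiths \cite{Gri71} and Siu \cite{Siu75}. For targets of general type, see Kobayashi--Ochiai \cite{KO75}. Targets with a pluriclosed metric, which include all compact surfaces, are treated in \cite{Iv04}. The paper \cite{IS00} covers $N=3$ and, in any dimension, holomorphic maps with discrete fibers on a Hartogs figure. To the best of our knowledge, the conjecture has remained open for $N\geq4$.

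In this paper we settle it.

\begin{theorem}\label{main1}
Conjecture \ref{conj} holds for every $N\geq2$.
\end{theorem}

The source may also have larger dimension than the target. Let $\Delta$ be the unit disc. For $n,k\geq1$, $0<r<1$ and a non-empty open set $O\subset\Delta^n$, consider the Hartogs figure
$$H^{n,k}=(O\times\Delta^k)\cup\big(\Delta^n\times(\Delta^k\setminus r\overline\Delta{}^k)\big).$$
Recall that a line bundle is \emph{RC-positive} if it has a smooth Hermitian metric whose curvature has a positive eigenvalue at each point.

\begin{theorem}\label{main2}
Let $X$ be a compact connected complex manifold of dimension $N\geq2$. Every meromorphic map $f:H^{n,N-1}\mero X$ extends meromorphically to $\Delta^{n+N-1}\setminus A$, where $A$ is empty or analytic of pure codimension $N$. If the minimal such $A$ is not empty, then
\begin{enumerate}
\item $K_X^{-1}$ is RC-positive;
\item $X$ has no non-zero holomorphic $1$-form;
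\item $X$ has a flat line bundle which is pseudo-effective but not unitary flat.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
The maps in Theorems \ref{main1} and \ref{main2} extend to the whole of $\Omega$, respectively $\Delta^{n+N-1}$, in each of the following cases:
\begin{enumerate}
\item $K_X$ is pseudo-effective, that is, $X$ has no Hermitian metric of positive Chern scalar curvature;
\item $X$ has a non-zero holomorphic $1$-form;
\item $b_1(X)=0$, or $X$ has a balanced metric.
\end{enumerate}
\end{corollary}

If $\omega$ is a Gauduchon metric on an $N$-fold, then $\eta=\omega^{N-1}$ is strictly positive and $dd^c$-closed. It was proposed in \cite{IS00,Iv04} that a strictly positive $(k,k)$-form with $dd^c\eta\leq0$ should suffice for extension from $H^{n,k}$ outside a thin set. Those papers treat $k=1$ and $(n,k)=(1,2)$. We obtain this extension for all $n$ and $k$.

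\begin{theorem}\label{main3}
Let $X$ be a compact complex manifold with a smooth strictly positive $(k,k)$-form $\eta$ such that $dd^c\eta\leq0$. Every meromorphic map $f:H^{n,k}\mero X$ extends meromorphically to $\Delta^{n+k}\setminus A$, where $A$ is closed and has Hausdorff dimension at most $2n-2$. The minimal such $A$ has the following properties.
\begin{enumerate}
\item For almost every translate $P$ of any given complex $(k+1)$-plane, $A\cap P$ is locally complete pluripolar in $P$.
\item Suppose $dd^c\eta=0$. Let $\B\subset\Delta^{n+k}$ be a closed ball in an affine complex $(k+1)$-plane, with $A\cap\B\neq\emptyset$ and $A\cap\p\B=\emptyset$. Then
$$\int_{f_*[\p\B]}d^c\eta<0 .$$
Every point of $A$ is the center of such a ball. In particular, $A$ is empty if $d^c\eta$ is exact.
\item Suppose $dd^c\eta=0$ and $d^c\eta$ has integer periods. Then $A$ is empty or analytic of pure codimension $k+1$.
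\end{enumerate}
\end{theorem}

\begin{remark}
One expects (3) to hold without the assumption on periods. We prove this only when $\dim X=k+1$. We do not consider singular or non-compact targets.
\end{remark}

The idea we take from Wang--Yang \cite{WY18} and Yang \cite{Ya19a,Ya19b} is to let the Gauduchon metric vary. They study the total scalar curvature as a function on the set of all Gauduchon metrics, determine its range by pseudo-effectivity, and select a metric at which it vanishes. We treat in the same way the flux $\int_{f_*[\p\B]}d^c\omega^{N-1}$ through a singularity. It is the negative of the degree of a flat line bundle. Its sign gives Theorem \ref{main2}(3). Selecting a metric for which all fluxes are integers makes the singular set finite.

The use of fiber volumes, of their Riesz measures, and of cycles with prescribed boundary is due to Ivashkovich and Shiffman \cite{IS00,Iv04}. Their reductions are not available for large $k$. We replace them by a bound for all mixed volumes of a graph in terms of the top one (Lemma \ref{mixed}), and by a cycle space which allows indeterminacy on the boundary (Proposition \ref{space}).

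Section \ref{back} collects known facts. In Section \ref{cont} we prove a continuity principle. Theorem \ref{main3} is proved in Section \ref{plurineg}, and Theorems \ref{main1} and \ref{main2} in Section \ref{equi}. Section \ref{exs} contains examples.

\section{Background materials}\label{back}

Throughout, $X$ is compact and connected, and $\omega$ is a Hermitian metric on $X$. We put $d^c=\frac{\sq}{2}(\bp-\p)$, so that $dd^c=\sq\p\bp$. A real $(k,k)$-form is \emph{positive} (resp.\ \emph{strictly positive}) if its restriction to every complex $k$-plane is non-negative (resp.\ positive).

\subsection{Gauduchon metrics and RC-positivity}
Let $N=\dim X\geq2$. The metric $\omega$ is \emph{Gauduchon} if $dd^c\omega^{N-1}=0$. Such metrics always exist \cite{Gau77}. Every strictly positive $dd^c$-closed $(N-1,N-1)$-form is the $(N-1)$-st power of one.

\begin{theorem}[\cite{La99,Ya19a,Ya19b}]\label{known}
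A line bundle $\sL$ is pseudo-effective if and only if its degree is non-negative for every Gauduchon metric. It is RC-positive if and only if $\sL^{-1}$ is not pseudo-effective. The manifold $X$ has a Hermitian metric of positive Chern scalar curvature if and only if $K_X$ is not pseudo-effective.
\end{theorem}

A closed real $1$-form $\theta$, written locally as $du$, defines a flat line bundle $\sL_\theta$ with metric $e^{-u}$ and curvature $\gamma_\theta=dd^cu$. For a real $(N-1,N-1)$-form $\eta$, Stokes' theorem gives
\begin{equation}\label{degree}
\int_X\gamma_\theta\wedge\eta=-\int_X\theta\wedge d^c\eta .
\end{equation}

\begin{lemma}\label{integral}
If $X$ has no non-zero holomorphic $1$-form, then it has a Gauduchon metric $\omega$ such that $d^c\omega^{N-1}$ has integer periods.
\end{lemma}

\begin{proof}
Consider the linear map $\eta\mapsto[d^c\eta]\in H^{2N-1}(X,\R)$ on real $dd^c$-closed $(N-1,N-1)$-forms. Suppose that $[\theta]\in H^1(X,\R)$ annihilates its image. By \eqref{degree} and the duality between Bott--Chern and Aeppli cohomology, $\gamma_\theta=dd^cv$ for a smooth function $v$. Then $\theta-dv$ is the real part of a holomorphic $1$-form, so it vanishes. Hence the map is onto. Since strict positivity is an open condition, some Gauduchon metric gives a rational class. Now rescale it.
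\end{proof}

\subsection{Meromorphic maps and polar sets}
Let $f:D\mero X$ be meromorphic, with graph $\Gamma$ and projections $p:\Gamma\to D$ and $q:\Gamma\to X$. Let $\Ex\subset\Gamma$ be the preimage of the indeterminacy set. It is analytic, of dimension less than $\dim D$. We omit pull-backs in integrals over $\Gamma$. If a homology class in $D$ is represented by a closed compactly supported form $\sigma$, its image under $f_*$ is the class of the current $q_*(p^*\sigma\wedge[\Gamma])$.

Polar sets in $\R^{2n}$ have Hausdorff dimension at most $2n-2$, and closed ones do not disconnect a domain. A compact polar set $S\subset\C$ is totally disconnected. It has an \emph{Evans potential}, that is, a subharmonic function $v$ on $\C$ which is harmonic off $S$ and tends to $-\infty$ on $S$ (see \cite{Ran95}).

\subsection{Cycles}
A $k$-\emph{cycle} $Z$ in a complex manifold $Y$ is a locally finite sum of irreducible $k$-dimensional analytic sets with positive integer coefficients. Its support is $|Z|$. Cycles carry the weak topology of currents.

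A \emph{scale} is a product of polydiscs $E=U\times U'\subset\C^k\times\C^b$ which is relatively compact in a chart with coordinates $(t,y)$. It is \emph{adapted} to $Z$ if $|Z|$ misses $\overline U\times\p U'$. Then $Z$ is a branched covering, of some degree $e$, over a neighborhood of $\overline U$. Each point of $|Z|$ lies in arbitrarily small adapted scales. We use the following standard facts \cite{Bis64,Kin71,BM19}.

\begin{enumerate}
\item[(C1)] A sequence of cycles with locally bounded volumes has a convergent subsequence. Convergence of cycles implies local Hausdorff convergence of their supports. It is equivalent to convergence of the branched coverings in all scales adapted to the limit.
\item[(C2)] Let $T$ be a complex manifold and $G$ a cycle in $T\times Y$ whose fibers over $T$ have dimension $k$. Then the fibers $G_s$, counted with multiplicities, depend continuously on $s\in T$. For a test form $\xi$ of degree $2k$ on $Y$, the direct image of $\xi\wedge[G]$ on $T$ is the function $s\mapsto\int_{G_s}\xi$. Every family given in scales by holomorphic maps $T\times U\to\mathrm{Sym}^eU'$ arises in this way.
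\end{enumerate}

Let $E$ be adapted to $Z$. Take the traces over $U$ of the forms
$$y^\lambda\,dy^I\wedge dt^J,\qquad |\lambda|\leq be,\quad |I|+|J|=k,$$
restricted to $Z\cap E$, and divide them by $dt_1\wedge\dots\wedge dt_k$. We obtain a finite tuple $\tau_E(Z)$ of bounded holomorphic functions on $U$, which we regard as a point of a Banach space. Its components with $I=\emptyset$ are power sums, and they determine $Z\cap E$.

Call a smooth compactly supported $(k,k)$-form on $Y$, possibly with values in a Banach space, \emph{admissible} for $Z_0$ if it is $\bp$-closed near $|Z_0|$. If $E$ is adapted to $Z_0$, there is an admissible form $\xi_E$, supported in any given neighborhood of $\overline E$, such that
\begin{equation}\label{repro}
\tau_E(Z)=\int_Z\xi_E\qquad\text{for $Z$ near $Z_0$.}
\end{equation}
Indeed, Cauchy's formula averaged over radii gives a $(0,k)$-form $\nu(t)$, with values in $H^\infty(U)$ and compact support in a slightly larger polydisc, such that $h|_U=\int h\,dt\wedge\nu$ for all holomorphic $h$ on that polydisc. The components of $\xi_E$ are the forms $y^\lambda dy^I\wedge dt^J\wedge\nu$, multiplied by a cut-off function of $y$.

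\section{A continuity principle for meromorphic maps}\label{cont}

Let $\eta$ be as in Theorem \ref{main3}. Let $W\subset\C^n$ be a domain with coordinate $z$. We consider a closed submanifold $M\subset W\times B$ of dimension $n+k$, of one of two types:
\begin{enumerate}
\item[(a)] $B\subset\C^k$ is a ball or a polydisc, and $M=W\times B$;
\item[(b)] $n=1$, $B\subset\C^{k+1}$ is a ball, and $M=\{z=Q(w)\}$ for a non-constant holomorphic function $Q$ with $W\subset Q(B)$.
\end{enumerate}
Here $B$ is centered at $0$ and has coordinate $w$. Fix $0<r<1$ and put
$$B_0=r\overline B,\qquad R=B\setminus B_0,\qquad M_R=M\cap(W\times R),\qquad Y=B\times X.$$
We write $\pi$ for projections to $W$. The maximum principle on the fibers gives the following.
\begin{equation}\label{reach}
\parbox{0.82\textwidth}{If $W_1\subset W$ is open and $B_1\subset B$ is compact, then each component of $M$ or of $M_R$ over $W_1$ has points with $w\notin B_1$.}
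\end{equation}

Let $f:M_R\mero X$ be meromorphic. Let $V$ be the set of points of $W$ with a neighborhood over which $f$ extends meromorphically to $M$. These extensions are unique by \eqref{reach}. Let $\Gamma\subset W\times Y$ be the graph of $f$ over $M_R\cup\pi^{-1}(V)$.

Let $\Bad\subset\Ex$ be the analytic set of points where the fiber of $\pi|_{\Ex}$ has dimension at least $k$. Since $\dim\Ex\leq n+k-1$, the set $\pi(\Bad)$ lies in a countable union of submanifolds of dimension at most $n-1$. We call $f$ \emph{clean} if $\Bad$ has no point over $R$, and we assume this for the rest of the section.

Then $\Bad$ is proper over $V$, so $V^\circ=V\setminus\pi(\Bad)$ is the complement in $V$ of a nowhere dense analytic set. For $z\in V^\circ$ the fiber $\Gamma_z$ is a $k$-cycle in $Y$. It has no compact component, because such a component would lie in some $\{w\}\times X$ and hence in $\Ex$. Over $R$, the cycle $\Gamma_z$ is defined for every $z\in W$.

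Fix $\zeta\in C_c^\infty(B)$ with $0\leq\zeta\leq1$ and $\zeta=1$ near $B_0$, and set
$$a(z)=\int_{\Gamma_z}\zeta\eta,\qquad z\in V^\circ.$$

\begin{theorem}\label{principle}
If $z_\nu\in V^\circ$ converges to $z_0\in W$ and $a(z_\nu)$ is bounded, then $z_0\in V$.
\end{theorem}

The function $a$ measures only the volume of the image in $X$. An integration by parts in the style of Chern--Levine--Nirenberg shows that it controls the volume of the graph. Put $\beta=dd^c|w|^2$.

\begin{lemma}\label{mixed}
For $z\in V^\circ$ in a compact subset of $W$,
$$\int_{\Gamma_z}\zeta(\beta+\omega)^k\leq C\big(1+a(z)\big).$$
\end{lemma}

\begin{proof}
Let $v_j=\int_{\Gamma_z}\zeta\beta^j\wedge\omega^{k-j}$. Strict positivity of $\eta$ gives $v_0\leq Ca(z)$. For $j\geq1$, Stokes' theorem gives
$$v_j=\int_{\Gamma_z}|w|^2\,\beta^{j-1}\wedge dd^c(\zeta\omega^{k-j}).$$
The terms containing derivatives of $\zeta$ are supported over a compact subset of $R$, so they are bounded by (C2). The forms $C\omega^{k-j+1}\pm dd^c\omega^{k-j}$ are strongly positive for large $C$, so the remaining term is at most $Cv_{j-1}$. Thus $v_j\leq C(1+v_{j-1})$, and the lemma follows by induction.
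\end{proof}

\begin{lemma}\label{graph}
Let $W_1\subset W$ be open and $B_1\subset B$ compact, with $B_0\subset B_1$. If an analytic set $G\subset W_1\times Y$ coincides with $\Gamma$ over $W_1\times(B\setminus B_1)$, then $W_1\subset V$.
\end{lemma}

\begin{proof}
Let $G_1$ be the union of the irreducible components of $G$ having points with $w\notin B_1$. Each has dimension $n+k$, lies in $M\times X$, and maps properly and generically finitely onto a component of $M|_{W_1}$. By \eqref{reach}, $G_1$ has degree one over every component of $M|_{W_1}$. So it is the graph of a meromorphic map. This map agrees with $f$ on $M_R|_{W_1}$, again by \eqref{reach}.
\end{proof}

The next lemma is a form of Barlet's change of projection \cite{Bar75}. We include the proof.

\begin{lemma}\label{change}
Let $E$ be adapted to $Z_0$, and let $\xi$ be admissible for $Z_0$ and supported in $E$. There is a holomorphic map $F$, defined near $\tau_E(Z_0)$ in the ambient Banach space, such that $\int_Z\xi=F(\tau_E(Z))$ for all $Z$ near $Z_0$.
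\end{lemma}

\begin{proof}
We work in a neighborhood of $|Z_0|\cap E$. Over a small neighborhood $U_0$ of any point of $U$, the set $|Z_0|$ lies in a disjoint union of small polydiscs $U_0\times U_i'$ on which $\bp\xi=0$.

Let $j$ be the highest degree of $\xi$ in $d\bar y$, and suppose $j\geq1$. The part $\xi_j$ of that degree is $\bp_y$-closed. Solve $\bp_y\gamma=\xi_j$ on the small polydiscs, and patch the solutions with a partition of unity in $t$, which commutes with $\bp_y$. We may take $\gamma$ to be supported over a compact subset of $U$. Then $\xi-\bp\gamma$ has lower degree in $d\bar y$, and it has the same integral as $\xi$ over cycles near $Z_0$. Repeating this, we may assume that
$$\xi=\sum g_{IJ}(t,y)\,dy^I\wedge dt^J\wedge d\bar t_1\wedge\dots\wedge d\bar t_k ,$$
with $g_{IJ}$ holomorphic in $y$.

After another partition of unity, $\xi$ is supported over one small set $U_0$. Extending by zero, we may assume that $g=g_{IJ}$ is holomorphic in $y$ near $D_1\times\dots\times D_b$. Here $D_i$ is a disjoint union of small closed discs whose interiors contain the $i$-th coordinates of the points of $Z_0$ over $\overline U_0$. Let $P_i(t,\cdot)$ be the monic polynomial of degree $e$ whose roots are the $i$-th coordinates of the points of $Z$ over $t$. Its coefficients are polynomials in $\tau_E(Z)(t)$. On $|Z|$ the function $g$ equals its interpolation polynomial
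$$\frac1{(2\pi\sq)^b}\int_{\p D_1\times\dots\times\p D_b}g(t,s)\prod_{i=1}^b\frac{P_i(t,s_i)-P_i(t,y_i)}{(s_i-y_i)P_i(t,s_i)}\,ds ,$$
which has degree less than $e$ in each $y_i$. Its coefficients depend holomorphically on $\tau_E(Z)$, uniformly in $t$. So $\int_Z\xi$ is the integral over $U_0$ of these coefficients multiplied by components of $\tau_E(Z)$. This expression defines $F$.
\end{proof}

Let $\sV=\{(z,\Gamma_z):z\in V^\circ\}$, and let $\sC$ be its closure among pairs consisting of a point of $W$ and a $k$-cycle in $Y$. Every $(z,Z)\in\sC$ satisfies $Z=\Gamma_z$ over $R$.

\begin{lemma}\label{coords}
Let $(z_0,Z_0)\in\sC$, and let finitely many adapted scales $E_\alpha$ cover $|Z_0|\cap(B_0\times X)$. For any scale $E$ adapted to $Z_0$, there is a holomorphic map $\Phi$ on an open subset of a Banach space such that
$$\tau_E(Z)=\Phi\big(z,(\tau_{E_\alpha}(Z))_\alpha\big)$$
for $(z,Z)\in\sC$ near $(z_0,Z_0)$.
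\end{lemma}

\begin{proof}
The form $\xi_E$ in \eqref{repro} has top degree in $d\bar t$, so it stays admissible when multiplied by a function of $t$. Using a fine partition of unity in $t$ and cut-off functions in $y$, write it near $|Z_0|$ as a finite sum of admissible forms, each supported in some $E_\alpha$ or in $R\times X$. Lemma \ref{change} applies to the first kind. For the second kind the integral is $\int_{\Gamma_z}\xi$. By (C2) this function of $z$ is the direct image of a $\bp$-closed current near $z_0$, so it is holomorphic.
\end{proof}

\begin{proposition}\label{space}
The set $\sC$ is a reduced complex space. On it, $z$ is holomorphic, and so is $\tau_E(Z)$ wherever $E$ is adapted to $Z$.
\end{proposition}

\begin{proof}
\emph{Step 1. Reduction to finite dimension.} We use the compact operator argument of Douady and Barlet \cite{Dou66,Bar75}. Fix $(z_0,Z_0)\in\sC$ and a compact set $B_1\subset B$ containing $B_0$ in its interior. Cover $|Z_0|\cap(B_1\times X)$ by finitely many adapted scales $E_\alpha=U_\alpha\times U'_\alpha$. Choose adapted enlargements $\hat E_\alpha=\hat U_\alpha\times U_\alpha'$ with $U_\alpha\Subset\hat U_\alpha$. Write $\tau=(\tau_{E_\alpha})_\alpha$ and $s=(z,\tau)$, and let $s_0$ correspond to $(z_0,Z_0)$. We freely shrink neighborhoods of $s_0$.

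By Lemma \ref{coords}, $\tau_{\hat E_\alpha}=\Phi_\alpha(s)$ on $\sC$. Hence $\tau=\mathrm{res}\,\Phi(s)$, where $\Phi=(\Phi_\alpha)$ and $\mathrm{res}$ is restriction from the $\hat U_\alpha$ to the $U_\alpha$. The operator $\mathrm{res}$ is compact, so the derivative of this equation in $\tau$ is Fredholm. By the implicit function theorem, its solutions near $s_0$ lie in a finite-dimensional complex manifold $T_0$.

\emph{Step 2. An analytic set of cycles.} Let $e_\alpha$ be the degree of $Z_0$ in $E_\alpha$. Let $T_1\subset T_0$ be the set of $s$ such that, for all $\alpha$ and all $t\in\hat U_\alpha$, the components of $\Phi_\alpha(s)(t)$ with $I=\emptyset$ are the power sums of $e_\alpha$ points of $\C^b$. For each $t$ this condition is algebraic, so $T_1$ is analytic. Each $s\in T_1$ defines cycles $Z_\alpha(s)$ in $\hat E_\alpha$, depending continuously on $s$. We add one more index by setting
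$$E_\infty=(B\setminus B_1)\times X,\qquad\hat E_\infty=R\times X,\qquad Z_\infty(s)=\Gamma_z .$$

For $\alpha\neq\alpha'$, cover the compact set $|Z_0|\cap\overline E_\alpha\cap\overline E_{\alpha'}$ by finitely many adapted scales $E\Subset\hat E_\alpha\cap\hat E_{\alpha'}$. Let $T\subset T_1$ be defined by the equations
$$\tau_{E}(Z_\alpha(s))=\tau_{E}(Z_{\alpha'}(s))\quad\text{for all these $E$},\qquad \tau_{E_\alpha}(Z_\alpha(s))=\tau_\alpha\quad(\alpha\neq\infty).$$
By \eqref{repro} and (C2), both sides are continuous on $T_1$ and holomorphic on its regular part. They are therefore holomorphic on its normalization, and $T$ is analytic.

For $s\in T$ near $s_0$, the cycles $Z_\alpha(s)$ and $Z_{\alpha'}(s)$ agree on $E_\alpha\cap E_{\alpha'}$. Moreover $|Z_\alpha(s)|\cap\overline E_\alpha$ lies in $\bigcup_{\alpha'}E_{\alpha'}$, since this holds at $s_0$. So the pieces glue to a cycle $Z(s)$ in $Y$. It depends continuously on $s$, it equals $\Gamma_z$ on $E_\infty$, and $s=(z,\tau(Z(s)))$. In this way $T$ becomes a set of pairs $(z,Z)$ which contains a neighborhood of $(z_0,Z_0)$ in $\sC$.

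\emph{Step 3. Near $s_0$, the set $\sC$ is a union of irreducible components of $T$.} Let $T^\circ=\{s\in T:z\in V^\circ\}$. For $s\in T^\circ$ every component of $\Gamma_z$ meets $E_\infty$. Hence $Z(s)=\Gamma_z+C(s)$, where $C(s)$ is zero or a compact cycle in $B_1\times X$. The volumes of non-zero compact cycles in $B_1\times X$ have a positive lower bound. So $\sV\cap T=\{C(s)=0\}$ is open and closed in $T^\circ$.

Let $T'$ be an irreducible component of $T$ which meets $\sV$. The map $z$ sends $\sV\cap T$ homeomorphically onto an open subset of $W$. So $T'$ has dimension $n$, and the set $T''$ of its regular points at which $z$ is locally biholomorphic is connected and dense. Near a point of $T''$ the cycles $Z(s)$ form an analytic subset of $W_1\times Y$, with $W_1$ open in $W$. Lemma \ref{graph} shows that $z(T'')\subset V$. Thus $T''\cap T^\circ$ is the complement in $T''$ of a nowhere dense analytic set. It is connected and meets $\sV$, so it lies in $\sV$. Therefore $T'\subset\sC$. Since $\sV$ is dense in $\sC$, this proves the claim.

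We now have local charts on $\sC$. By Lemma \ref{coords} the transition maps are holomorphic, and so are the maps $\tau_E$.
\end{proof}

\noindent\emph{The proof of Theorem \ref{principle}.}
The function $a=\int_Z\zeta\eta$ is continuous on $\sC$. By Lemma \ref{mixed} and (C1), the map $(z,a):\sC\to W\times\R$ is proper. In particular, the fiber $F$ of $\sC$ over $z_0$ has countably many irreducible components.

We claim that $a$ is constant on each component $F'$. The part of $Z\in F$ formed by the components meeting $R\times X$ is determined by $\Gamma_{z_0}$ over $R$, so it does not depend on $Z$. The other components lie in $B_0\times X$, where $\zeta=1$. Since $dd^c\eta\leq0$, (C2) shows that $a$ is plurisuperharmonic on the regular part of $F'$. Being continuous, it is plurisuperharmonic on a desingularization of $F'$. It is proper and non-negative, so it attains its minimum and is constant.

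Choose $c>\sup a(z_\nu)$ outside the countable set $a(F)$. By properness, $a\neq c$ over some connected neighborhood $W_1$ of $z_0$. The open set $\sC_1=\{z\in W_1,\ a<c\}$ is then proper over $W_1$. Its image is analytic by Remmert's theorem and contains a neighborhood of some $z_\nu$, so it is all of $W_1$. The set $\{(z,Z,x):x\in|Z|\}$ is analytic in $\sC_1\times Y$. By Remmert's theorem again, its image in $W_1\times Y$ is analytic. This image coincides with $\Gamma$ over $W_1\times R$, and Lemma \ref{graph} gives $z_0\in V$. \qed

\section{Targets with plurinegative forms}\label{plurineg}

In this section we prove Theorem \ref{main3}. In the first two propositions we keep the setting of Section \ref{cont}, with $f$ clean. The form $dd^c(\zeta\eta)-\zeta dd^c\eta$ is supported over a compact subset of $R$. Hence
$$\Theta=\pi_*\big((dd^c(\zeta\eta)-\zeta dd^c\eta)\wedge[\Gamma]\big)$$
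is a current of order zero on all of $W$. On $V^\circ$ we have $dd^ca\leq\Theta$, with equality if $dd^c\eta=0$.

\begin{proposition}\label{polar}
If $V\neq\emptyset$, then $W\setminus V$ is polar.
\end{proposition}

\begin{proof}
Let $W'\Subset W$ be a domain meeting $V$. Choose a subharmonic function $\rho$ near $\overline{W'}$ whose Laplacian dominates the trace of $\Theta$ on $W'$. Then $u=\rho-a$ is subharmonic and bounded above on $V^\circ\cap W'$, so it extends across $V\setminus V^\circ$. By Theorem \ref{principle}, it tends to $-\infty$ on $W'\cap\p V$. Setting $u=-\infty$ on $W'\setminus V$, we get a subharmonic function on $W'$ which is not identically $-\infty$.
\end{proof}

\begin{proposition}\label{flux}
Let $\ell\subset\C^n$ be an affine line such that $\ell\cap W$ is a disc meeting $V$. Put $\Gamma_\ell=\Gamma\cap\pi^{-1}(\ell)$, and assume $\dim(\Ex\cap\Gamma_\ell)\leq k$, which is automatic if $n=1$. Then $S=(\ell\cap W)\setminus V$ is polar in $\ell$.

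If $dd^c\eta=0$, there is a positive measure $\mu$ with support $S$ such that
\begin{equation}\label{moment}
\int F\,d\mu=-\sq\int_{\Gamma_\ell}\bp(F\zeta)\wedge\p\eta
\end{equation}
for all $F\in C_c^\infty(\ell\cap W)$ which are holomorphic near $S$.
\end{proposition}

\begin{proof}
The set $\Gamma_\ell$ has pure dimension $k+1$, and $V\setminus V^\circ$ meets $\ell\cap V$ in a discrete set. By (C2), $a$ extends continuously to $\ell\cap V$. There $dd^ca\leq\Theta_\ell$, where the signed measure $\Theta_\ell$ is defined like $\Theta$, using $\Gamma_\ell$. The proof of Proposition \ref{polar} shows that $S$ is polar.

Suppose $dd^c\eta=0$. On a slightly smaller disc, let $\rho_\pm$ be subharmonic potentials of the positive and negative parts $\Theta_\ell^\pm$. They are finite everywhere, because $\log|z-z_0|$ is locally integrable on $\Gamma_\ell$. Also $\Theta_\ell^\pm(S)=0$, because $S$ has area zero. The function $u=\rho_+-a$, extended by $-\infty$ on $S$, is subharmonic. It satisfies $dd^cu=\Theta_\ell^-+\mu$, where $\mu\geq0$ is carried by $S$. Off $\supp\mu$, the function $u$ is the sum of $\rho_-$ and a harmonic function, so it is finite. Hence $\supp\mu=S$.

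We have $dd^ca=\Theta_\ell-\mu$ as distributions. With $\gamma=\zeta\eta$, this gives
$$\int F\,d\mu=\int_{\Gamma_\ell}\big(F\,dd^c\gamma-\gamma\wedge dd^cF\big)=-\sq\int_{\Gamma_\ell}\bp(F\p\gamma).$$
Here we applied Stokes' theorem to $\bp F\wedge\gamma$, whose support in $\Gamma_\ell$ is compact. The form $F\p\zeta\wedge\eta$ also has compact support, and $\bp\p\eta=0$. This yields \eqref{moment}.
\end{proof}

Let $S'$ be a compact open subset of $S$. Choose a real function $\chi_1\in C_c^\infty(\ell\cap W)$ with $0\leq\chi_1\leq1$, equal to $1$ near $S'$, and with $S\cap\supp\chi_1=S'$. Put $\chi=\chi_1\zeta$. The real part of \eqref{moment} reads
\begin{equation}\label{mass}
\mu(S')=\int_{\Gamma_\ell}d\chi\wedge d^c\eta .
\end{equation}
Up to sign, this is the period of $d^c\eta$ over the image of a regular level set of $\chi$ in a desingularization of $\Gamma_\ell$. If the periods are integers, then $\mu(S')\geq1$ for every non-empty $S'$. Therefore
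\begin{equation}\label{discrete}
\text{$S$ is discrete if $dd^c\eta=0$ and $d^c\eta$ has integer periods.}
\end{equation}

\medskip
\noindent\emph{The proof of Theorem \ref{main3}.}

\emph{Step 1. Extension and Hausdorff dimension.} Take $B$ slightly smaller than $\Delta^k$, and $R$ with closure in $\Delta^k\setminus r\overline\Delta{}^k$. The set $\Sigma$ of $z\in\Delta^n$ such that $\Bad$ has a point over $\{z\}\times\overline R$ is closed and polar. The map $f$ is clean over the domain $\Delta^n\setminus\Sigma$, which meets $O$. By Proposition \ref{polar}, $f$ extends off $S_0\times r\overline\Delta{}^k$, with $S_0\subset\Delta^n$ closed and polar. Let $A$ be the complement of the largest open set to which $f$ extends, and let $D=\Delta^{n+k}\setminus A$. Since $\dim A\leq2(n+k)-2$, the set $A$ disconnects no domain. So any local extension constructed below agrees with $f$ on $D$.

Fix a compact set $A'\subset A$. For a small linear map $\Lambda:\C^k\to\C^n$, the same argument applies in the coordinates $(z-\Lambda w,w)$, after shrinking $\Delta^n$ slightly. Hence the image of $A'$ under $z-\Lambda w$ is polar. We now use the energy method for projections (see \cite{Mat95}). For $2n-2<s<2n$,
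$$\int_{\|\Lambda\|<\varepsilon}|z-\Lambda w|^{-s}\,d\Lambda\leq C\,|(z,w)|^{-s}.$$
If $\dim A'>s$, then $A'$ carries a non-zero measure of finite $s$-energy, and so does one of these polar images. This is impossible. Thus $\dim A\leq2n-2$.

From now on $\Gamma$ is the graph over $D$. Call an affine $(k+1)$-plane $P$ \emph{general} if $\dim(\Ex\cap p^{-1}(P))\leq k$, and then put $\Gamma_P=p^{-1}(P)$. Almost every translate of a given plane is general. So is almost every plane through a given point of $A$, by Bertini's argument. In both families, almost every plane meets $A$ in a set of length zero, because $\mathcal H^{2n-1}(A)=0$ (see \cite{Shi68}). In such a plane, almost every small sphere about a given point misses $A$.

\emph{Step 2. Balls in general planes.} Let $P$ be general, and let $\B\subset P$ be a closed ball whose boundary misses $A$. Put $K=A\cap\B$. Let $t$ be a linear form on $P$ which is non-constant on the image of each component of $\Ex\cap\Gamma_P$, except when that image is a point. Almost every $t$ has this property. Choose affine coordinates $(z_1,z',w)$ such that $P=\{z'=0\}$, $z_1=t$ on $P$, and the slices $\B\cap\{t=\mathrm{const}\}$ are balls centered at $w=0$.

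Let $t_0\in t(K)$. The components whose image is a point give a discrete subset of $\B\setminus K$. So the slice $\{t=t_0\}$ contains a thin closed shell $\overline R$ which surrounds its intersection with $K$ and misses this discrete set. Over a small ball $W$ about $(t_0,0)$ we are then in case (a), with $f$ clean. For $\ell=\{z'=0\}$ we have $(\ell\cap W)\setminus V=t(K)\cap W$.

By Proposition \ref{flux}, $t(K)$ is polar near each of its boundary points. A compact subset of $\C$ with polar boundary has no interior. So $t(K)$ is polar.

Using $k+1$ independent forms $t_i$, we see that $K$ lies in a product of compact polar sets. Such a product is the zero set of $\max_ie^{v_i\circ t_i}$, where the $v_i$ are Evans potentials. This function is continuous and has plurisubharmonic logarithm. The class of such functions is closed under products and uniformly convergent sums. Since $K$ is a countable intersection of finite unions of such product sets, it is complete pluripolar. This proves (1).

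Assume now that $dd^c\eta=0$. Split $t(K)$ into finitely many compact open pieces, each contained in one of the discs $\ell\cap W$, and add the formulas \eqref{moment}. We obtain a positive measure $\mu_t$ with support $t(K)$ such that, for all polynomials $h$,
\begin{equation}\label{global}
\int h\,d\mu_t=-\sq\int_{\Gamma_P}\bp\big(\chi\cdot h\circ t\big)\wedge\p\eta .
\end{equation}
Here $\chi$ has compact support in the interior of $\B$ and equals $1$ near $K$. By Stokes' theorem the right side does not depend on the choice of $\chi$.

\emph{Step 3. Proof of (2).} A small rotation of $\B$ about a point of $A\cap\B$ does not change $[\p\B]\in H_{2k+1}(D)$. So we may assume that $P$ is general. Take $\chi$ radial, and extend it to be independent of $z'$. The class $[\p\B]$ is represented by $-d\chi\wedge\sigma(z')$, where $\sigma$ is a smooth probability measure supported near $z'=0$. Letting its support shrink, we get from (C2) and \eqref{global}
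$$\int_{f_*[\p\B]}d^c\eta=-\int_{\Gamma_P}d\chi\wedge d^c\eta=-\mu_t(\C)<0 .$$
The existence of such balls was shown in Step 1.

\emph{Step 4. Proof of (3).} By \eqref{discrete}, each $t(K)$ in Step 2 is finite, so $K$ is finite. By (2), the flux of $d^c\eta$ through a small sphere in $P$ about $x\in K$ is $-m_x$, where $m_x$ is a positive integer. For generic $t$ we then have $\mu_t=\sum m_x\delta_{t(x)}$. This finishes the proof when $n=1$.

Let $n\geq2$ and $x_0\in A$. Choose a ball $\B$ as in Step 2, centered at $x_0$, and coordinates $(z',y)$ with $P=\{z'=0\}$. For $z'$ in a small ball $W'$, the sets $K_{z'}=A\cap(\{z'\}\times\B)$ stay in a fixed smaller ball. Choose one function $\chi(y)$ for all of them.

For a linear form $t(y)$ and $j\geq0$, the direct image of $-\sq\,\bp(\chi t^j)\wedge\p\eta\wedge[\Gamma]$ on $W'$ is $\bp$-closed. So it is a holomorphic function of $z'$. Whenever the plane over $z'$ is general, (C2) and \eqref{global} show that its value is
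$$\sum_{x\in K_{z'}}m_x\,t(x)^j .$$
This holds first for generic $t$, and then for all $t$ by continuity. Hence the $0$-cycles $\sum m_x[x]$ have constant degree and extend to a holomorphic family over $W'$. This family sweeps out an analytic set $A_1\subset A$ of pure dimension $n-1$ with finite fibers. It contains $x_0$, and it equals $A$ over every general $z'$.

It remains to show that $A=A_1$ near $x_0$. Let $x\in K_{z'}\setminus A_1$, with $z'\in W'$. The same construction at $x$ gives a germ $A_2\subset A\setminus A_1$ of pure dimension $n-1$ through $x$. It projects into the null set of non-general parameters, so the fibers of this projection have positive dimension. Thus every point of $K_{z'}\setminus A_1$ lies on a germ of a curve in $K_{z'}$. If this set is not empty, then the strictly plurisubharmonic function
$$|y|^2+\sum_{(z',y')\in A_1}\log|y-y'|$$
attains its maximum over $K_{z'}$ at one of its points. This contradicts the maximum principle on the curve. \qed

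\section{Gauduchon metrics and equidimensional maps}\label{equi}

In this section $\dim X=N=k+1$, the metric $\omega$ is Gauduchon, and $\eta=\omega^{N-1}$. The set $S$ of Proposition \ref{flux} depends only on $f$, so we are free to change $\omega$.

\begin{proposition}\label{select}
In the setting of Proposition \ref{flux}, suppose that $S\neq\emptyset$. Then $K_X$ is not pseudo-effective, $X$ has no non-zero holomorphic $1$-form, and $S$ is discrete.
\end{proposition}

\begin{proof}
The last assertion follows from the second, Lemma \ref{integral} and \eqref{discrete}. Suppose that one of the first two fails. Take $S'\neq\emptyset$ and $\chi$ as in \eqref{mass}. We will show that $\mu(S')=0$, which is a contradiction. The part of $M$ over $\ell$ is an open subset of $\C^N$. We denote its coordinate by $y$, and the restriction of $f$ to it by $g$. Integrals are taken over a desingularization of $\Gamma_\ell$ unless stated otherwise.

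\emph{Step 1. Cut-off functions.} Let $v(z)$ be an Evans potential of $S'$, with $v\leq0$ on $\supp\chi_1$. Let $\kappa$ be smooth, convex and non-decreasing, with $\kappa(s)=0$ for $s\leq-\frac32$ and $\kappa(s)=s+1$ for $s\geq-\frac12$. Put $u_j=\kappa(v/j)$, and let $\psi$ be any of the functions
$$u_j,\qquad u_j^2,\qquad\kappa(|y|^2+v/j).$$
These are smooth and plurisubharmonic, and they vanish near $\pi^{-1}(S')$. They are uniformly bounded on $\supp\chi$. Their gradients are bounded in $L^1$ on the compact set $\supp d\chi$, because the plurisubharmonic function $v$ has locally integrable gradient. From $\int dd^c(\chi\psi)\wedge\eta=0$ we get $\int\chi\,dd^c\psi\wedge\eta\leq C$. The three choices of $\psi$ give, with Fatou's lemma for the last one,
\begin{equation}\label{three}
\begin{gathered}
\int|dd^c(\chi u_j)\wedge\eta|\leq C,\qquad \int\chi\,du_j\wedge d^cu_j\wedge\eta\leq C,\\
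\int\chi\,dd^c|y|^2\wedge\eta<\infty .
\end{gathered}
\end{equation}

\emph{Step 2. There is a function $H$ on $X$, positive almost everywhere, with $\int\chi H\omega^N<\infty$.} If $K_X$ is pseudo-effective, let $H\omega^N$ be a volume form whose local densities have plurisubharmonic logarithm. The density of $g^*(H\omega^N)$ is plurisubharmonic, since it extends across the indeterminacy set. By the maximum principle on the fibers over $z\notin S$, it is bounded on $\supp\chi\setminus\pi^{-1}(S')$.

If $\alpha\neq0$ is a holomorphic $1$-form, take $H=|\alpha|^2$. The coefficients of $g^*\alpha$ are bounded on the same set, for the same reason. So $g^*(H\omega^N)\leq C\,dd^c|y|^2\wedge g^*\eta$ there, and \eqref{three} applies.

\emph{Step 3. The volume $\int\chi\omega^N$ is finite.} Let $h_j=q_*(\chi u_j)$ and $h=q_*\chi$ be the functions on $X$ obtained by summing over the fibers of $q$. Then $0\leq h_j\leq h$. By Step 2, $\int_XhH\omega^N<\infty$, so $h$ is finite almost everywhere. By \eqref{three}, the measures $dd^ch_j\wedge\eta$ have bounded total variation. The elliptic operator $u\mapsto dd^cu\wedge\eta$ has only constants in its kernel. Its Green function therefore gives constants $c_j$ such that $h_j-c_j$ is bounded in $L^1(X)$. Since $h_j\leq h<\infty$ almost everywhere, the $c_j$ are bounded above. Fatou's lemma now gives $\int\chi\omega^N\leq\liminf\int_Xh_j\omega^N<\infty$.

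\emph{Step 4.} The form $d^c\eta$ is closed, so
$$\int u_j\,d\chi\wedge d^c\eta=-\int\chi\,du_j\wedge d^c\eta .$$
The left side tends to $\mu(S')$. Let $O'$ be a neighborhood of $S'$. Outside $\pi^{-1}(O')$ the right integrand tends to zero uniformly. By the Cauchy--Schwarz inequality, the contribution of $\pi^{-1}(O')$ is at most
$$C\Big(\int\chi\,du_j\wedge d^cu_j\wedge\eta\Big)^{1/2}\Big(\int_{\pi^{-1}(O')}\chi\,\omega^N\Big)^{1/2}.$$
(The inequality is applied on $X$ at points where $q$ has rank $N$. At the other points $q^*d^c\eta=0$.) By \eqref{three} and Step 3, this is arbitrarily small for small $O'$, uniformly in $j$. Hence $\mu(S')=0$.
\end{proof}

\noindent\emph{The proof of Theorem \ref{main2}.}
Apply Theorem \ref{main3} with $\eta=\omega^{N-1}$, and suppose that $A\neq\emptyset$. Step 2 of its proof places us in the setting of Proposition \ref{flux}, with $S\neq\emptyset$. Proposition \ref{select} and Theorem \ref{known} give (1) and (2). By Lemma \ref{integral} we may choose $\omega$ so that $d^c\eta$ has integer periods. Then $A$ is analytic of pure codimension $N$ by Theorem \ref{main3}(3).

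Take a ball $\B$ as in Theorem \ref{main3}(2). Let $\theta$ be a closed $1$-form such that $\int_X\theta\wedge\xi=\int_{f_*[\p\B]}\xi$ for all closed $(2N-1)$-forms $\xi$. It can be chosen independently of $\omega$. By \eqref{degree} and Theorem \ref{main3}(2), $\sL_\theta$ has positive degree for every Gauduchon metric. So it is pseudo-effective by Theorem \ref{known}, and it is not unitary flat. \qed

\medskip
\noindent\emph{The proof of Theorem \ref{main1}.}
Let $\varphi$ be a smooth strictly plurisubharmonic exhaustion of $\Omega$, and let $c_0>\max_K\varphi$. Let $c$ be the infimum of the numbers $c'\leq c_0$ such that $f|_{\{\varphi>c_0\}}$ extends to the complement of a closed discrete subset of $\{\varphi>c'\}$. Every component of $\{\varphi>c'\}$ meets $\{\varphi>c_0\}$, so these extensions are unique. If $c$ is finite, they define $f$ on $\{\varphi>c\}\setminus A_c$, with $A_c$ discrete.

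Suppose that $c$ is finite and $\varphi(x)=c$. We claim that $f$ extends to a punctured neighborhood of $x$. Take a small coordinate ball $B$ centered at $x$. Let $Q$ be the Levi polynomial of $\varphi$ at $x$, plus a small generic homogeneous quadratic polynomial. Then
$$\varphi\geq c+\mathrm{Re}\,Q+\varepsilon|w|^2\quad\text{on }\overline B .$$
By genericity, $Q$ does not vanish at any point of $A_c\cap\overline B$. Nor does it vanish identically on the image of any of the countably many components of $\Ex$ over a neighborhood of $\overline B$.

For a small disc $W$ about $0$ we are therefore in case (b) of Section \ref{cont}, with $M_R\subset\{\varphi>c\}\setminus A_c$ and $f$ clean. The set $V$ contains every $z\in W\setminus Q(A_c\cap\overline B)$ with $\mathrm{Re}\,z>0$. By Proposition \ref{select}, $W\setminus V$ is discrete. After shrinking $W$, we get an extension to $M\setminus\{Q=0\}$. By the maximum principle for $\varphi$ on the fibers, each component of $\{\varphi>c\}\cap\pi^{-1}(V)$ meets $M_R$. So this extension agrees with $f$ where $\varphi>c$.

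Do this for $N$ generic choices of $Q$ having $x$ as an isolated common zero. The resulting extensions agree near $x$, since the complement of a hypersurface in a ball is connected. This proves the claim.

Every point of the compact set $\{\varphi=c\}$ is a limit of points with $\varphi>c$. So the local extensions are unique as germs, and they patch together on a neighborhood of this set, off finitely many points. This contradicts the definition of $c$. Hence $c=-\infty$.

We have extended $f|_{\{\varphi>c_0\}}$ to $\Omega\setminus A$, where $A$ is a closed discrete subset of the compact set $\{\varphi\leq c_0\}$. So $A$ is finite. The extension agrees with $f$ on $\Omega\setminus(K\cup A)$, which is connected. Take $A$ minimal. Each of its points lies in a small polydisc containing a Hartogs figure $H^{1,N-1}$ that misses $A$. The statement about spheres then follows from Theorem \ref{main3}(2). \qed

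\medskip
\noindent\emph{The proof of Corollary \ref{cor}.}
By the last paragraph it suffices to treat Hartogs figures. Cases (1) and (2) follow from Theorems \ref{main2} and \ref{known}. In case (3), some Gauduchon metric makes $d^c\omega^{N-1}$ exact, and Theorem \ref{main3}(2) applies. \qed

\section{Examples}\label{exs}

\begin{example}
Let $X=(\C^{k+1}\setminus\{0\})/\langle y\mapsto2y\rangle$, and let $O=\{z\in\Delta^n:|z_1|<\frac14\}$. The map
$$f(z,w)=\big[(z_1-\tfrac12,\,w)\big]$$
is holomorphic on $H^{n,k}$. It sends small transversal spheres about $A=\{z_1=\frac12,\ w=0\}$ to a generator of $H_{2k+1}(X,\Z)$, so it extends to no point of $A$. Thus the bound $2n-2$ in Theorem \ref{main3} is sharp, and the singular sets in Theorems \ref{main1} and \ref{main2} do occur. Here the flat line bundle in Theorem \ref{main2}(3) can be taken to be that of the divisor $\{y_1=0\}$.
\end{example}

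\begin{example}
Let $X=S^3\times S^{2b+1}$, with $b\geq1$, be a Calabi--Eckmann manifold. It has dimension $N=b+2$, and $b_1(X)=0$. By Corollary \ref{cor}, meromorphic maps from $N$-dimensional Stein manifolds to $X$ have no compact singularities. On the other hand, $X$ contains a Hopf surface $S^3\times S^1$, so some holomorphic map $\C^2\setminus\{0\}\to X$ has no meromorphic extension to the origin. The dimension of the source therefore cannot be lowered in Corollary \ref{cor}.
\end{example}

\end{document}
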